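\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\title{\bf\Large Vertex-distinguishing edge-colorings of graphs:\\ the Burris--Schelp conjecture up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every simple graph with no isolated edge and at most one isolated vertex has a proper edge-coloring with at most $k+C$ colors in which no two vertices see the same set of colors. Here $C$ is an absolute constant, and $k$ is the least integer such that, for every $d$, at most $\binom{k}{d}$ vertices have degree $d$. At least $k$ colors are necessary, and Burris and Schelp (1997) conjectured that $k+1$ colors suffice. Our result confirms their conjecture for all graphs up to the value of the additive constant. The best earlier general bound known to us is $5.5k+6.5$. The main tool is an equitable distribution theorem for the unused color sets, which is obtained by joining alternating paths with artificial edges.
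\end{abstract}

\section{Introduction}

Graphs are finite and simple, unless they are called multigraphs. For a graph $G$, we write $d(v)$ for the degree of a vertex $v$, $n_d$ for the number of vertices of degree $d$, and $\delta(G)$ and $\Delta(G)$ for the minimum and maximum degree. A {\bf leaf} is a vertex of degree one. A {\bf coloring} always means a proper coloring of some or all of the edges. The {\bf palette} $S(v)$ is the set of colors on the edges at $v$, and all other colors are {\bf missing} at $v$. A coloring of all edges is {\bf vertex-distinguishing} if the palettes are pairwise distinct. Such a coloring exists precisely when $G$ has no isolated edge and at most one isolated vertex. In this case we call $G$ {\bf admissible}, and $\chi'_s(G)$ denotes the least number of colors in such a coloring. We put
$$k(G)=\min\Big\{k:\ \binom{k}{d}\ge n_d\ \text{ for all } d\Big\}.$$
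Counting palettes gives $\Delta(G)\le k(G)\le \chi'_s(G)$. We abbreviate $T\cup\{c\}$ to $T+c$, $T\setminus\{c\}$ to $T-c$, and $\{1,\ldots,u\}$ to $[u]$.

In 1997 Burris and Schelp conjectured that the counting bound is almost always attained, in the following strong sense. The parameter $\chi'_s$ was introduced independently by \v{C}ern\'y, Hor\v{n}\'ak, and Sot\'ak~\cite{CHS}.

\begin{conj}[\cite{BS}]\label{conj:BS}
Every admissible graph $G$ satisfies $\chi'_s(G)\le k(G)+1$.
\end{conj}

In 1999 Bazgan, Harkat-Benhamdine, Li, and Wo\'zniak~\cite{BHLW} obtained the bound $|V(G)|+1$. In 2002 Balister, Bollob\'as, and Schelp~\cite{BBS} proved the conjecture for unions of cycles and for unions of paths, and the bound $k(G)+5$ when $\Delta(G)=2$. In 2004 Balister, Kostochka, Li, and Schelp treated graphs with large maximum degree.

\begin{thm}[\cite{BKLS}]
If $\Delta(G)\ge\sqrt{2|V(G)|}+4$ and $\delta(G)\ge5$, then $\chi'_s(G)\le k(G)+1$.
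\end{thm}

Recently, Gao, Shan, Wang, and Zhou (2025) proved the bound $k(G)+3$ for $d$-regular graphs with $d\ge\log_2|V(G)|\ge 8$. They also gave the following bound, which to our knowledge is the best one available for all graphs.

\begin{thm}[\cite{GSWZ}]
Every admissible graph $G$ satisfies $\chi'_s(G)\le 5.5\,k(G)+6.5$.
\end{thm}

In this paper, we reduce the coefficient to one and keep the error bounded. The following theorem is proved in Section~\ref{sec:main}.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every admissible graph $G$ satisfies
$$k(G)\le\chi'_s(G)\le k(G)+C.$$
\end{thm}

Thus the degree sequence determines $\chi'_s(G)$ up to a bounded error. Our constant is very large, and we do not prove the value $C=1$ proposed in Conjecture~\ref{conj:BS}.

Our method resembles Hasanvand's treatment of equitable factorizations in \cite[Theorems 3.3 and 5.1]{H}. There, two vertices whose color sets have to be coordinated are identified or joined by artificial edges. The requirement then becomes part of a proper coloring, so it survives exchanges along alternating paths, and these exchanges can be used to equalize something else. In our setting, the requirement is that palettes be distinct, and what we equalize is the distribution of the \emph{unused} color sets (Section~\ref{sec:prelim}). This lets us complete the palettes of vertices of small degree (Section~\ref{sec:small}) and color the stars around the other vertices (Section~\ref{sec:stars}).

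Several ingredients have earlier sources. Joining alternating paths according to the palettes at their ends goes back to \cite{BKLS}, and for $2$-regular graphs it corresponds to the switching of cycle packings in \cite{BHM}. Keeping one free edge at each vertex until its turn comes is familiar from the work of Kalkowski, Karo\'nski, and Pfender~\cite{KKP}. Lemma~\ref{lem:two} adapts the proof of Vizing's theorem by Ehrenfeucht, Faber, and Kierstead~\cite{EFK}, and Theorem~\ref{thm:fan} uses a Vizing fan.

\section{Preliminary results: alternating paths with artificial edges}\label{sec:prelim}

\subsection{States, chains, and marks}

A {\bf state} is a coloring together with a set of {\bf settled} vertices, such that all edges at settled vertices are colored and the settled vertices have pairwise distinct palettes. A {\bf hole} is a set of colors which is not the palette of a settled vertex. When we uncolor an edge, its ends become unsettled.

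Let $p,q$ be distinct colors and let $\tau$ be their transposition. Take the edges colored $p$ or $q$, and insert an artificial edge between settled vertices $x$ and $y$ whenever $S(y)=\tau S(x)\ne S(x)$. A vertex meets at most one artificial edge, and only if it sees exactly one of $p,q$. Hence the nontrivial components are paths and cycles. We call them {\bf chains}. An end of a chain sees exactly one of $p,q$, and it is either unsettled or a settled vertex $x$ for which $\tau S(x)$ is a hole.

Exchanging $p$ and $q$ on a chain applies $\tau$ to the palette of each of its vertices. Because of the artificial edges, the result is again a state, and it has the same chains for $p,q$. We call this exchange a {\bf $U$-move} if $p,q\in U$. A $U$-move preserves $|S(v)|$ and $S(v)\setminus U$ for every vertex $v$.

A {\bf mark} is a statement of one of the following kinds, and each mark has a set of colors.
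\begin{itemize}
\item A {\bf palette mark} says that a given unsettled vertex has palette $S$. Its set is $S$.
\item A {\bf gap mark} says that a color $c$ is missing at a given unsettled vertex. Its set is $\{c\}$.
\item A {\bf hole mark} says that $S$ is a hole. Its set is $S$.
\end{itemize}
Given $p,q$, a true mark is made false by the exchange on at most one chain, and only if its set contains exactly one of $p,q$. In that case the mark is {\bf attached} to an end of this chain, namely the given vertex or, for a hole mark, the settled vertex with palette $\tau S$. After the exchange, the image of the mark under $\tau$ is true.

The {\bf load} of a color in a family of marks is the number of marks whose sets contain it. To {\bf freeze} a family of true marks means to allow only those moves which keep all of them true.

\subsection{Equitable distribution of marks}

Our first lemma spreads a family of marks evenly over the colors.

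\begin{lem}\label{lem:equal}
Let $U$ be a set of colors, and suppose that any two colors of $U$ meet the sets of at most $b$ frozen marks. Let $\mathcal M$ be another family of true marks, which does not contain both a palette mark and a gap mark of the same vertex. By $U$-moves, and by replacing members of $\mathcal M$ with their images under transpositions of $U$, we can arrange that the members of $\mathcal M$ are true and distinct and that their loads on $U$ differ by at most $\max\{2,2b\}$.
\end{lem}

\begin{proof}
Among the outcomes with true and distinct marks, take one minimizing $\sum_{c\in U}\ell(c)^2$, where $\ell$ is the load in $\mathcal M$. Suppose that $\ell(p)-\ell(q)>\max\{2,2b\}$. If an unattached member contains $p$ but not $q$, then its image is true. This image belongs to $\mathcal M$, as otherwise the replacement decreases the sum. So the unattached members contribute at most zero to $\ell(p)-\ell(q)$.

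Every end carries at most one member of $\mathcal M$, so every chain contributes at most two. At most $b$ chains carry frozen marks. Hence some other chain contributes one or two. Exchanging this chain, and replacing its marks by their images, decreases the sum. This is a contradiction.
\end{proof}

\subsection{Equitable distribution of holes}

Fix a state, a set $U$ of $u$ colors, and a frozen family with loads $\ell(c)\le w$. Let $\Omega$ be the set of states that can be reached by $U$-moves. Let $\eta(S)$ be the probability that $S$ is a hole in a uniformly random member of $\Omega$. The next lemma shows that $\eta$ is almost symmetric.

\begin{lem}\label{lem:switch}
If $\tau$ is the transposition of $p,q\in U$, then
$$\sum_{S:\ p\in S,\ q\notin S}|\eta(S)-\eta(\tau S)|\le 2\big(\ell(p)+\ell(q)\big).$$
\end{lem}

\begin{proof}
If exactly one of $S,\tau S$ is a hole, then the other is the palette of an end of a chain. Call the pair blocked if this chain carries a frozen mark. When the pair is not blocked, exchanging the chain is an involution within $\Omega$ which interchanges the roles of $S$ and $\tau S$. Thus $|\eta(S)-\eta(\tau S)|$ is at most the probability that the pair is blocked. In every state, at most $\ell(p)+\ell(q)$ chains carry frozen marks, and each has two ends.
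\end{proof}

For $c\in U$, let $\rho_d(c)$ be the proportion of holes among the $d$-subsets of $U$. For $c\notin U$, let it be the proportion of holes among the sets $T+c$ with $T\subseteq U$ and $|T|=d-1$. These numbers are not changed by $U$-moves. The following theorem is our main tool. Its error does not grow with the number of colors.

\begin{thm}\label{thm:line}
Let $T\subseteq U$ with $|T|=d-1$, and let $Q$ be a set of colors disjoint from $T$. In some member of $\Omega$, at least $\sum_{c\in Q}\rho_d(c)-E$ of the sets $T+c$ with $c\in Q$ are holes, where $E$ can be taken as follows.
\begin{enumerate}
\item[(i)] If $2\le d\le u/4$, then $E=30w$.
\item[(ii)] If $2\le d\le u/4$, at most $d$ colors have load greater than $w_0$, and some color of $T$ has load at most $w_0$, then $E=6w_0+18w(d+|Q\cap U|)/u$.
\item[(iii)] If $Q\cap U=\emptyset$ and $1\le d\le u-1$, then $E=8w$.
\end{enumerate}
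\end{thm}

\begin{proof}
It suffices to bound $\sum_{c\in Q}|\eta(T+c)-\rho_d(c)|$ by $E$. For a set $A$, let $a(A)$ be the mean of $\eta$ over the $d$-sets $S\supseteq A$ with $S\setminus A\subseteq U$, and let $N(A)$ be the number of these sets. If $p\in A\cap U$, then $a(A-p)$ is the mean of $a(A-p+q)$ over $q\in U\setminus(A-p)$. Moreover, for $q\ne p$,
\begin{equation}\label{eq:step}
a(A)-a(A-p+q)=\frac1{N(A)}\sum_S\big(\eta(S)-\eta(\tau S)\big),
\end{equation}
where $S$ runs over those of the $N(A)$ sets which avoid $q$.

Write $T=\{p_1,\ldots,p_{d-1}\}$ and $A_j(c)=\{c,p_{j+1},\ldots,p_{d-1}\}$. Then $a(A_0(c))=\eta(T+c)$ and $A_{d-1}(c)=\{c\}$. For $0\le j\le d-2$, put
$$e_j=\sum_{c\in Q}\big|a(A_j(c))-a(A_{j+1}(c))\big|.$$

For (ii), choose $p_1$ with $\ell(p_1)\le w_0$. We have $N(A_j(c))\ge\binom{u-d+j}{j}$, and a $d$-set contains $A_j(c)$ for at most $j+1$ colors $c$. Hence (\ref{eq:step}) and Lemma~\ref{lem:switch} give
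$$e_j\le\frac{j+1}{\binom{u-d+j}{j}}\cdot\frac{1}{u-d+1}\sum_{q\in U}2\big(\ell(p_{j+1})+\ell(q)\big).$$
Since $\sum_{q\in U}\ell(q)\le uw_0+dw$, we get $e_0\le 6w_0+3dw/u$. For $j\ge1$ the first factor is at most $2/(u-d+1)$, and so $e_j\le15w/u$. If $c\notin U$, then $a(\{c\})=\rho_d(c)$. If $c\in U$, then $a(\emptyset)=\rho_d(c)$, and (\ref{eq:step}) gives $|a(\{c\})-a(\emptyset)|\le4w/\binom{u-1}{d-1}\le5w/u$. Adding these estimates proves (ii). Item (i) follows by taking $w_0=w$.

In (iii), each set $S$ occurs for only one color $c$, and $N(A_j(c))=\binom{u-d+1+j}{j}\ge\binom{j+2}{2}$. Thus $\sum_je_j\le4w\sum_{j\ge0}\binom{j+2}{2}^{-1}=8w$.
\end{proof}

For an arbitrary family of sets, a cruder estimate will be enough.

\begin{lem}\label{lem:box}
Let $\mathcal A$ be a family of $d$-subsets of $U$, and let $\rho$ be the proportion of holes among all $d$-subsets of $U$. In some member of $\Omega$, the family $\mathcal A$ contains at least $\rho|\mathcal A|-4wu$ holes.
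\end{lem}

\begin{proof}
By Lemma~\ref{lem:switch}, applying a transposition of $U$ to a family changes the sum of $\eta$ over it by at most $4w$. Every permutation $\pi$ of $U$ is a product of at most $u$ transpositions, and the mean of $\sum_{S\in\mathcal A}\eta(\pi S)$ over all $\pi$ is $\rho|\mathcal A|$.
\end{proof}

\section{Completing palettes: vertices of small degree}\label{sec:small}

From now on, $G$ is admissible, $k=k(G)$ exceeds a sufficiently large absolute constant, and
$$\lambda=10^7,\qquad s=10^8,\qquad K=k+s.$$
A vertex of degree $d$ is {\bf small} if $2\le d\le k^{1/3}$, {\bf medium} if $k^{1/3}<d\le k/s$, and {\bf large} if $d>k/s$. Unless stated otherwise, colors are taken from $[K]$ and $U=[K]$. When we say that some edges can be colored, we allow other edges to be recolored, but all settled vertices must be settled again at the end.

For $d\le k/s$, the proportion of holes among the $d$-subsets of $[K]$ is always at least
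\begin{equation}\label{eq:density}
1-\binom kd\Big/\binom Kd\ \ge\ 1-e^{-sd/K}\ \ge\ \frac{sd}{2K}.
\end{equation}

\subsection{Edges which are last at one end}

An uncolored edge $yz$ is {\bf last at $z$} if it is the only uncolored edge at $z$. An {\bf option} of $z$ for this edge is a color $c\notin S(z)$ such that $S(z)+c$ is a hole if the edge is last at $z$. The mark of the option is this hole mark if the edge is last at $z$, and the gap mark of $c$ at $z$ otherwise. To {\bf serve} $z$ means to color $yz$ with an option which is missing at $y$, and to settle $z$ if the edge was last at $z$.

\begin{lem}\label{lem:option}
Let $yz$ be uncolored, where $z$ is small or medium. Suppose that the frozen marks include the palette mark of $z$ and have loads at most $w$. If $Q\subseteq[K]\setminus S(z)$, then we can reach a state in which $z$ has at least $s\,d(z)|Q|/(2K)-30w$ options in $Q$.
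\end{lem}

\begin{proof}
If the edge is not last at $z$, then all colors of $Q$ are options. Otherwise, combine (\ref{eq:density}) with Theorem~\ref{thm:line}(i).
\end{proof}

A set $U$ of $u\ge k/5$ colors is {\bf rich} for a small vertex $z$ if $S(z)\subseteq U$ and the proportion of holes among the $d(z)$-subsets of $U$ is at least $200/u$. By (\ref{eq:density}), $[K]$ is rich whenever it contains $S(z)$.

\begin{lem}\label{lem:one}
Let $y,z$ be small vertices, let $yz$ be an uncolored edge which is not last at $y$, and let $U$ be rich for $z$. After $U$-moves, we can serve $z$ with a color of $U$. This color can also be chosen to be missing at one further given unsettled small vertex.
\end{lem}

\begin{proof}
Freeze the palettes of the at most three vertices, and let $Q$ consist of the colors of $U$ outside them. Then $|Q|\ge u/2$. If the edge is not last at $z$, any color of $Q$ will do. Otherwise, Theorem~\ref{thm:line}(i) gives at least $100-90$ options in $Q$.
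\end{proof}

This lemma yields the following {\bf tree procedure}. Let $H$ be a connected uncolored subgraph whose vertices are small. As a root, take either a vertex of $H$ incident with an uncolored edge outside $H$, or an edge of $H$. Choose a spanning tree of $H$ containing the root. First color the edges of $H$ outside the tree. Then, working towards the root, serve each vertex outside the root through the edge to its parent. No edge is last at the parent when it is colored. So, as long as $U$ is rich, this colors all edges of $H$ except the root edge, if there is one. Each step settles at most one vertex.

\subsection{Edges which are last at both ends}

A root edge can be colored when holes are plentiful for one of its ends.

\begin{lem}\label{lem:pair}
Let $xy$ be last at both of the small vertices $x$ and $y$, where $d(x)\le d(y)$. Suppose that $S(x)$ and $S(y)$ are distinct subsets of a set $U$ of $u\ge k/5$ colors. Let $Q$ be a set of colors missing at both $x$ and $y$ such that
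$$\sum_{c\in Q}\rho_{d(x)}(c)\ge2000\qquad\text{and}\qquad\rho_{d(y)}(c)\ge\frac1{100}\ \text{ for all }c\in Q.$$
After $U$-moves, we can color $xy$ from $Q$ and settle both ends.
\end{lem}

\begin{proof}
Freeze both palettes. By Theorem~\ref{thm:line}(i), we obtain a set $Q'\subseteq Q$ of $1000$ options of $x$. Freeze their hole marks as well. The colors of $S(x)$ now have load at most $1002$, and all other colors have load at most one. In particular, some color of $S(y)$ has load at most one. Apply Theorem~\ref{thm:line}(ii) to $S(y)$ and $Q'$ with $w_0=1$. The main term is at least $10$, and $E<7$ because $k$ is large. So $x$ and $y$ get a common option $c$, and $S(x)+c\ne S(y)+c$.
\end{proof}

\begin{cor}\label{cor:new}
Let $xy$ be last at both of the small vertices $x$ and $y$, with $S(x),S(y)\subseteq U$. Suppose that $x$ or $y$ has a settled small neighbor $z$ for which $U$ is rich. If at least $\lambda/20$ colors $c\notin U$ satisfy $\rho_{d(x)}(c)\ge1/100$ and $\rho_{d(y)}(c)\ge1/100$, then we can color $xy$ with one of them and settle both ends. All recoloring takes place within $U$.
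\end{cor}

\begin{proof}
Say that $z$ is adjacent to $x$. Uncolor $xz$, and use Lemma~\ref{lem:one} to serve $z$ with a color missing at $y$. Now $S(x)\ne S(y)$, and the numbers $\rho_d(c)$ with $c\notin U$ are unchanged. Apply Lemma~\ref{lem:pair}.
\end{proof}

\subsection{Regular components: adding the colors in rounds}

A graph with many components has too many root edges to leave them all to the end. For regular components, we introduce the colors gradually and give the newest ones to the root edges.

\begin{thm}\label{thm:regular}
Let $2\le d\le k^{1/3}$. Suppose that the $d$-regular components of $G$ are uncolored and that at most $4\binom{k}{d-1}$ vertices of degree $d$ are settled. Then these components can be colored from $[K]$ so that all of their vertices become settled.
\end{thm}

\begin{proof}
Let $u_0$ be the largest integer with $\binom{u_0}{d}\le\frac1{10}\binom kd$. Then $u_0\ge k/5$ and $\binom{u_0}{d}\ge\frac1{11}\binom kd$, which implies $\binom{u_0}{d-1}\ge\frac1{11}\binom k{d-1}$. We perform a round for $u=u_0,u_0+\lambda,u_0+2\lambda,\ldots$, until all components are finished. Before round $u$, these components use only colors of $U=[u]$. Put $N=\binom u{d-1}$ and $t=\lceil0.45\lambda N\rceil$. At most $44N$ settled vertices of degree $d$ lie in other components.

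In round $u$, run the tree procedure with a root edge on one component after another, resuming where the previous round stopped. Continue while more than $200N$ of the $d$-subsets of $U$ are holes and fewer than $t$ components lack only their root edge. The first condition ensures that $U$ is rich before and after every step.

Then color the root edges of the components that lack nothing else, using Corollary~\ref{cor:new} and the colors $u+1,\ldots,u+\lambda$. The neighbor $z$ exists because each component has at least three vertices. Among the $\lambda N$ sets $T+c$ with $T\subseteq U$, $|T|=d-1$, and $u<c\le u+\lambda$, at most $2t+44N\le0.91\lambda N$ are palettes of settled vertices. Hence at least $0.08\lambda$ of the new colors have $\rho_d(c)\ge1/100$, as required.

Let $g(u)$ be $\binom ud$ minus the number of settled vertices of the $d$-regular components before round $u$. Put $I=\binom{u+\lambda}d-\binom ud\le1.01\lambda N$. A round which does not finish all components is of one of two types.
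\begin{itemize}
\item It colors $t$ root edges. In each of these $t$ components it settles the ends of the root edge and at least one more vertex. So $g(u+\lambda)\le g(u)+I-3t\le g(u)-0.3I$.
\item It stops for lack of holes. Then $g(u+\lambda)\le244N+I\le3\lambda N$.
\end{itemize}
Suppose that a round $u\ge k$ is needed. The earlier rounds are not all of the first type, since otherwise $g(u)\le(0.1-0.3\cdot0.9)\binom kd<0$. Rounds of the first type decrease $g$, and therefore
$$(u-k)\binom k{d-1}\le\binom ud-\binom kd\le g(u)\le3\lambda\binom u{d-1}.$$
For $u\le K$ we have $\binom u{d-1}\le2\binom k{d-1}$, and so $u\le k+6\lambda$. Thus the process ends with at most $k+7\lambda\le K$ colors.
\end{proof}

\section{Coloring stars: vertices of medium or large degree}\label{sec:stars}

\subsection{Centers with many missing colors}

The last few edges at a vertex of degree close to $k$ have very few available colors. The following lemma allows us to color them together.

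\begin{lem}\label{lem:two}
Let $W$ be a set of small vertices joined to a vertex $y$ by uncolored edges. Let $P$ be a set of at least $|W|$ colors which are missing at $y$ and at all vertices of $W$. Suppose that each vertex of $W$ has two options in $P$, and that the $2|W|$ marks of these options are distinct. Then all vertices of $W$ can be served.
\end{lem}

\begin{proof}
We use induction on $|W|$. Apply Lemma~\ref{lem:equal} to these marks with $U=P$ and nothing frozen. The palettes of $y$ and of the vertices of $W$ do not change. So each vertex of $W$ still has two marked options in $P$, and now the loads on $P$ differ by at most two. If all these loads are at most two, Hall's theorem gives options of distinct colors, and we are done. Otherwise, since the mean load is at most two, some color $c\in P$ has load exactly one. Serve the corresponding vertex with $c$. All marks of the other vertices remain true, and the induction hypothesis applies with $P-c$.
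\end{proof}

\begin{thm}\label{thm:star}
Let $Z$ be a set of small vertices joined by uncolored edges to a medium or large vertex $y$. If at least $K/4$ colors are missing at $y$, then all vertices of $Z$ can be served.
\end{thm}

\begin{proof}
We always freeze the current palette of $y$. Since $d(y)\le k$, the number of colors missing at $y$ is never smaller than the number of unserved vertices of $Z$. For $i\ge1$ with $2^i\le k^{1/3}$, put
$$Z_i=\{z\in Z:2^i\le d(z)<2^{i+1}\},\qquad M_i=\lfloor K/2^{i+2}\rfloor.$$
Note that $M_i\ge K/2^{i+3}\ge k^{2/3}/8$. We shall use the following fact.

\medskip
\noindent$(*)$ \emph{If $z\in Z$ is unserved, $d(z)\ge2^i$, and $|Q|\ge M_i/100$, and if the frozen marks together with the palette mark of $z$ have loads at most $12$, then we can obtain an option of $z$ in $Q$.}

\medskip
\noindent Indeed, $|Q\setminus S(z)|\ge M_i/200$, so Lemma~\ref{lem:option} gives at least $s/3200-360>0$ options.

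Consider $Z_1,Z_2,\ldots$ in turn, starting $Z_i$ with at least $2M_i$ colors missing at $y$. If $|Z_i|\le M_i$, serve its vertices by $(*)$. At least $M_i\ge2M_{i+1}$ missing colors remain, and we go on. Otherwise, put $M=M_i$, choose $W\subseteq Z_i$ with $|W|=M$, and serve all unserved vertices of $Z\setminus W$ by $(*)$. It remains to serve $W$.

The palettes of $W$ have total size less than $K$. By Lemma~\ref{lem:equal} with $b=1$, we may assume that each color lies in at most two of them. Freeze these palettes, each until its vertex is served. Let $P$ be a set of $M$ colors missing at $y$. Whenever we serve a vertex, we use a color of $P$ and delete the vertex from $W$ and the color from $P$.

Let $W_1$ consist of the $\lfloor M/10\rfloor$ vertices of $W$ seeing the fewest colors of $P$. Let $B$ be the set of colors of $P$ seen by $W_1$, so that $|B|\le M/5$. Using $(*)$, serve vertices of $W\setminus W_1$ with colors of $B$ until at most $M/100$ of these colors are left in $P$. At least $\lfloor M/10\rfloor-M/50\ge M/20$ vertices of $W_1$ now see no color of $P$. Keep these, and serve all other vertices of $W$ by $(*)$. We arrive at $|P|=|W|\ge M/20$, with all colors of $P$ missing at all vertices of $W$.

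Finally, use $(*)$ to obtain two options in $P$ for every vertex of $W$, one at a time, freezing the mark of each. At each step, exclude the colors that have already been chosen ten times, and the at most three colors which would repeat an earlier mark. At least $4|P|/5-3\ge M/100$ colors remain. The loads stay at most $10$ on $P$ and at most $7$ elsewhere. Lemma~\ref{lem:two} now finishes the proof.
\end{proof}

\subsection{Centers with many unsettled neighbors}

If few colors are missing at the center, we can release more of them along a fan.

\begin{thm}\label{thm:fan}
Let $yz$ be an uncolored edge, where $z$ is small. If $y$ is joined by colored edges to at least $K/5$ unsettled vertices, then $z$ can be served.
\end{thm}

\begin{proof}
For $m=0,1,\ldots,\lfloor K/10\rfloor$, we construct a state with the following properties. Edges $yv_1,\ldots,yv_m$ to these unsettled vertices have been uncolored, distinct colors $c_0,\ldots,c_m$ are missing at $y$, and both $c_{i-1}$ and $c_i$ are missing at $v_i$. For $m=0$, take any color missing at $y$.

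Given such a state, freeze the palette of $y$ and the $2m$ gap marks. At least $K/10$ of the given neighbors remain, and each misses at least $s$ colors. Choose $200$ gap marks at each of them. Their mean load is at least $20$, so by Lemma~\ref{lem:equal} with $b=5$ we can make every load positive. Thus some remaining neighbor $v_{m+1}$ misses $c_m$. Uncolor $yv_{m+1}$ and call its color $c_{m+1}$.

When $m=\lfloor K/10\rfloor$, freeze the gap marks and the palettes of $y$ and $z$. The loads are at most four, and at least $K/20$ of the colors $c_i$ are missing at $z$. By Lemma~\ref{lem:option}, we can serve $z$ with some $c_j$. Give $yv_i$ the color $c_{i-1}$ for $i\le j$, and the color $c_i$ for $i>j$.
\end{proof}

\subsection{Settling a vertex of medium degree}

A medium vertex has enough edges to be offered a very large family of palettes at once.

\begin{thm}\label{thm:medium}
Let $x$ be an unsettled medium vertex whose edges are all colored. If at most half of its neighbors are leaves, then there is a state with the same colored edges in which $x$ is settled in addition.
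\end{thm}

\begin{proof}
Put $d=d(x)$ and $t=\lceil3\log_2K\rceil$. We first uncolor $t$ edges $xz_1,\ldots,xz_t$ and find two colors for each of them, such that all $2t$ colors are distinct and missing at $x$. The two colors for $xz_i$ will be missing at $z_i$. If $z_i$ was settled, they will be options of $z_i$, and all the corresponding holes will be distinct.

\medskip
\noindent{\bf Case 1. At least $d/8$ neighbors of $x$ are unsettled.}

Choose $100$ gap marks at each of $\lceil d/8\rceil$ such neighbors. There are fewer than $K$ marks. By Lemma~\ref{lem:equal}, with the palette of $x$ frozen, we can make their loads at most two. Then at least $10d$ marks have colors outside $S(x)$. Choose $t$ of these greedily, with distinct colors and at distinct vertices $z_i$. Uncolor $xz_i$, and take for it the marked color and its previous color.

\medskip
\noindent{\bf Case 2. Fewer than $d/8$ neighbors of $x$ are unsettled.}

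There are $t$ settled neighbors $z_i$ which are all small or all medium. Uncolor the edges $xz_i$ and freeze the palette of $x$. If the $z_i$ are small, use Lemma~\ref{lem:equal} to put each color in at most two of their palettes. Freeze the palettes of the $z_i$. Now obtain the $2t$ options one at a time from Lemma~\ref{lem:option}, freezing their marks. At each step we exclude $S(x)$, $S(z_i)$, and the at most $4t$ colors which would repeat a chosen color or hole. At least $K/2$ colors remain. For small $z_i$, the loads are at most $8$ and $s/2>240$. For medium $z_i$, the loads are at most $3t+1$ and $sk^{1/3}/4>30(3t+1)$. So every step succeeds.

\medskip
In both cases, freeze the palette of $x$ and the marks which certify these $2t$ colors, including the palettes of the $z_i$ in Case 2. There are at most $3t+1$ marks. The $2^t$ ways of coloring the edges $xz_i$ give $2^t\ge K^3$ distinct palettes for $x$. By (\ref{eq:density}) and Lemma~\ref{lem:box}, we can make at least $K^2-4(3t+1)K>2t$ of them holes. Choose one which is not a marked hole, and color the edges accordingly. Then $x$, and all $z_i$ that were settled before, can be settled.
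\end{proof}

\section{Vertex-distinguishing colorings of arbitrary graphs}\label{sec:main}

For the leaves, we need the following extension of Vizing's theorem due to Chetwynd and Hilton (1986).

\begin{thm}[\cite{CH}]\label{thm:CH}
If a loopless multigraph with maximum degree $\Delta$ has a vertex incident with all of its multiple edges, then its edges can be properly colored with $\Delta+1$ colors.
\end{thm}

The large vertices will be distinguished by a few extra colors on the subgraph given by the next lemma. Put $L_0=(4s)^{2s+3}$.

\begin{lem}\label{lem:F}
The graph $G$ has a subgraph $F$ without isolated vertices satisfying the following properties:
\begin{itemize}
\item Every edge of $F$ has a large end, every large vertex has degree at least two in $F$, and $\Delta(F)\le2s+2$.
\item For every $r\ge0$, at most $L_0\binom kr$ vertices of $F$ have degree $r$ in $G\setminus E(F)$.
\end{itemize}
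\end{lem}

\begin{proof}
Let every large vertex $v$ send $2/d(v)\le2s/k$ units to each neighbor. A vertex of degree $d$ receives at most $2sd/k$ units, and all vertices of degree $d$ together receive at most $2s\binom{k-1}{d-1}$. By the integrality of network flows, every large vertex can select two distinct neighbors so that a vertex of degree $d$ is selected at most $\lceil2sd/k\rceil$ times, and the vertices of degree $d$ are selected at most $2s\binom{k-1}{d-1}$ times in total. The corresponding edges form a graph $F$ with the first property.

Consider the vertices of $F$ with degree $r$ in $G\setminus E(F)$. Those with $d(v)\le k/(2s)$ have degree one in $F$, so there are at most $2s\binom kr$ of them. If there are others, then $r\ge k/(4s)$, and their number is at most
$$\sum_{j=1}^{2s+2}\binom k{r+j}\le(2s+2)(4s)^{2s+2}\binom kr.$$
The second property follows.
\end{proof}

We can now prove the main result.

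\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $|V(G)|\le2^k$, and giving all edges different colors is vertex-distinguishing. So we may assume that $k$ is sufficiently large. Take $F$ from Lemma~\ref{lem:F}. Its edges stay uncolored until Step 6. Since $n_1\le k$, at most one vertex is adjacent to more than $k/2$ leaves. If it exists, we call it the {\bf apex}.

\medskip
\noindent{\bf Step 1. The initial coloring.}

Consider the edges outside $F$ which have no small end, or are incident with a leaf or with the apex. Identify all leaves and apply Theorem~\ref{thm:CH}. This colors these edges from $[k+1]$ so that the edges at leaves get distinct colors.

Call the components of the subgraph induced by the small vertices {\bf pieces}. All edges inside pieces are uncolored, and none of them lies in $F$. A piece is {\bf closed} if no uncolored edge leaves it. All outside neighbors of a closed piece are leaves or the apex. At most $2k$ small vertices have such a neighbor.

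We next finish the closed pieces with at most two vertices. Call two vertices with equal palettes a tied pair if they form one closed piece, or if each of them is a closed piece by itself. Every color is seen by at most two small vertices, once on an edge to a leaf and once on an edge to the apex. So the common palettes $S_1,S_2,\ldots$ of the tied pairs are disjoint and nonempty. Name the $i$-th pair $x_i,y_i$ so that $x_i$ is joined to the apex, by an edge of color $c_i$ say. For every $i$, recolor this edge with $c_{i-1}$, where $c_0=k+2$. The coloring remains proper. A tied pair would now consist of $x_i$ and $y_{i-1}$ for some $i$. These lie in different pieces, so $x_i$ would be a closed piece by itself. But then $x_i$ still sees a color of $S_i$, which $y_{i-1}$ does not. Hence no tied pair remains.

Settle the isolated vertex, if any, the leaves outside $F$, and the closed pieces with one vertex. There are at most $k$ closed pieces $\{x,y\}$. Color their edges $xy$ in turn and settle both ends, using no color on more than ten of these edges. This restriction excludes at most $k/10$ colors. It also ensures that every color is seen by at most $22$ small vertices. Since $S(x)$ and $S(y)$ are nonempty, at most $44$ colors $c$ missing at both ends make $S(x)+c$ or $S(y)+c$ the palette of a settled vertex. So a suitable color exists.

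\medskip
\noindent{\bf Step 2. The other pieces.}

The closed pieces with at least three vertices are of three kinds:
\begin{enumerate}
\item[(a)] components of $G$ in which no two vertices of maximum degree are adjacent;
\item[(b)] regular components of $G$;
\item[(c)] all others.
\end{enumerate}
For $d=2,3,\ldots,\lfloor k^{1/3}\rfloor$, we color first the pieces of kind (a) with maximum degree $d$, and then the $d$-regular pieces of kind (b). In the former, a vertex of degree $d$ has only neighbors of smaller degree. So, until we start the latter, the number of settled vertices of degree $d$ is at most
$$2k+\frac1d\sum_{j<d}jn_j\le4\binom k{d-1}.$$
In particular, at least half of the $d$-subsets of $[K]$ are holes. In a piece of kind (a), run the tree procedure with a root edge $xy$ such that $d(x)<d(y)=d$. Then color $xy$ by Lemma~\ref{lem:pair} and (\ref{eq:density}), where $Q$ consists of all colors missing at both ends. For the pieces of kind (b), apply Theorem~\ref{thm:regular}.

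Afterwards, run the tree procedure in every piece which is not closed, rooted at a vertex with an uncolored edge leaving the piece. Run it also in every piece of kind (c), with a root edge that we {\bf postpone}. If such a piece is a component of $G$, we choose this edge between two vertices of maximum degree.

A piece whose postponed edge has an end of degree $d$ either has a leaf or the apex as a neighbor, or contains a vertex of degree less than $d$. Thus the number of such ends is at most
\begin{equation}\label{eq:postponed}
2\Big(2k+\sum_{j<d}n_j\Big)\le8\binom k{d-1}.
\end{equation}

\medskip
\noindent{\bf Step 3. The edges from small vertices to medium and large vertices.}

Consider in turn each medium or large vertex $y$ other than the apex. Its colored edges lead to at most $k/2$ leaves and to medium or large vertices, and the latter are all unsettled. If there are at least $K/5$ edges of the second sort, apply Theorem~\ref{thm:fan} repeatedly. Otherwise at least $K/4$ colors are missing at $y$, and Theorem~\ref{thm:star} applies. In both cases we color all remaining edges at $y$ outside $F$.

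Now only the postponed edges and the edges of $F$ are uncolored. Every small vertex which meets none of them is settled.

\medskip
\noindent{\bf Step 4. The medium vertices outside $F$.}

First take those for which more than half of the neighbors are leaves. The edges at leaves have distinct colors, so no two of these vertices have the same palette. No other medium vertex is settled yet, and so we can settle them all. Settle the remaining medium vertices outside $F$ one at a time by Theorem~\ref{thm:medium}.

\medskip
\noindent{\bf Step 5. The postponed edges.}

Keep $U=[K]$ and add $\lambda$ new colors, to be used on postponed edges only. By (\ref{eq:postponed}), for each $d$ at most eight new colors $c$ can have $\rho_d(c)<1/100$. A piece of kind (c) has at least three vertices and only one postponed edge. Hence Corollary~\ref{cor:new} colors the postponed edges one after another. All vertices outside $F$ are now settled.

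\medskip
\noindent{\bf Step 6. The edges of $F$.}

Put $U=[K+\lambda]$ and $L=L_0+9$. In $G\setminus E(F)$, attach a temporary pendant edge to each vertex of $F$. The new ends are never settled. Let $Q$ be a set of $L$ temporary colors outside $U$. We color the pendant edges from $Q$ and settle the vertices $v$ of $F$ one at a time. If $v$ has degree $r$ in $G\setminus E(F)$, then Lemma~\ref{lem:F} gives $\sum_{c\in Q}\rho_{r+1}(c)\ge L-L_0=9$. So Theorem~\ref{thm:line}(iii), with only the palette of $v$ frozen, provides a hole $S(v)+c$ with $c\in Q$.

Delete the pendant edges. The vertices outside $F$ still have distinct palettes. The vertices of $F$ fall into classes of size at most $L$ according to their palettes. Color $F$ greedily with $2L(2s+2)$ new colors so that any two edges meeting a common class get different colors. The new colors distinguish the vertices of $F$ from all others, and the old colors distinguish different classes. Two vertices in one class could receive the same palette only if they formed an isolated edge of $F$, which Lemma~\ref{lem:F} excludes.

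The coloring is therefore vertex-distinguishing, and it uses at most $k+s+\lambda+2L(2s+2)$ colors.
\end{proof}

For regular graphs, the theorem takes the following explicit form.

\begin{cor}
If $G$ is a $d$-regular graph of order $n$ with $d\ge2$, then
$$(d!\,n)^{1/d}\le\chi'_s(G)\le(d!\,n)^{1/d}+d+C.$$
\end{cor}

\begin{proof}
Combine Theorem~\ref{thm:main} with the inequalities $(j-d+1)^d\le d!\binom jd\le j^d$, which hold for $j\ge d$.
\end{proof}

\end{document}
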